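# Graphs without near-twins are reconstructible, and $O(n\log\log n)$ edges suffice for edge reconstruction

Claude

*Autonomous unpublished manuscript*

**Abstract.** A set $A$ of vertices is *locating* if the vertices outside $A$ have pairwise distinct neighbourhoods in $A$. We prove the Kelly–Ulam reconstruction conjecture for every $n$-vertex graph with a locating set of size at most $cn/\log\log n$. It follows that any counterexample contains two vertices whose neighbourhoods differ in only $O(\log\log n\cdot\log\log\log n)$ places. Applied to line graphs, the theorem proves Harary's edge reconstruction conjecture for all graphs with at least $Cn\log\log n$ edges. This improves Müller's 1977 bound of $n\log n$, and passes the $n\sqrt{\log n}$ barrier that Pyber established for Nash-Williams' lemma.

## 1. Introduction

Graphs are finite and simple, and $\log$ is to base 2. The *$k$-deck* of an $n$-vertex graph is the multiset of isomorphism types of its $k$-vertex induced subgraphs. The *deck* is the $(n-1)$-deck. A graph is *reconstructible* if its deck determines it up to isomorphism, and *edge-reconstructible* if the multiset of its edge-deleted subgraphs does.

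Kelly and Ulam conjectured that every graph with at least three vertices is reconstructible [10]. Harary conjectured that every graph with at least four edges is edge-reconstructible [8]. Both conjectures are open; see the surveys [3, 5].

### Previous results

Vertex reconstruction is known for graphs on at most 13 vertices [12] and for a number of highly structured classes. These include trees, regular graphs, disconnected graphs, outerplanar graphs and maximal planar graphs (see [3, 5]). Heinrich, Kiyomi, Otachi and Schweitzer [9] recently added interval graphs, and stressed how few classes without built-in regularity are known to be reconstructible. Müller [13] and Bollobás [2] proved that almost every graph is reconstructible, using the fact that large induced subgraphs of a random graph occur only once.

For edge reconstruction there are general criteria that assume no structure. Lovász [11] showed that $m>\frac12\binom n2$ edges suffice. Müller [14] weakened this condition to $2^{m-1}>n!$, so that $n\log n$ edges suffice. To our knowledge, this order of magnitude has remained the best in terms of $n$ and $m$ alone. Caunter and Nash-Williams showed that average degree about $2\log\Delta$ suffices, where $\Delta$ is the maximum degree (see [3]).

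These edge results rest on an inclusion–exclusion argument known as Nash-Williams' lemma [15]. Pyber [16] constructed graphs with $\Omega(n\sqrt{\log n})$ edges that satisfy the conclusion of that lemma. Hence that conclusion alone cannot give a smaller bound.

### New results

A set $A\subseteq V(G)$ is *locating* if the sets $N(v)\cap A$, for $v\notin A$, are pairwise distinct. Supersets of locating sets are locating. Let $\operatorname{loc}(G)$ be the least size of a locating set. Throughout, $c_1,\dots,c_5$ are positive absolute constants.

**Theorem 1.** *Every graph $G$ with $n\ge4$ vertices and*
$$\operatorname{loc}(G)\le \frac{c_1\,n}{\log\log n}$$
*is reconstructible.*

For comparison, every graph without twins has $\operatorname{loc}(G)\le 5n/8$ [4].

A vertex $y\notin\{u,v\}$ *distinguishes* $u$ and $v$ if it is adjacent to exactly one of them. Distinct vertices are *$D$-near-twins* if fewer than $D$ vertices distinguish them.

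**Theorem 2.** *Let $n\ge16$ and $D=\lceil c_2\log\log n\cdot\log\log\log n\rceil$. Every $n$-vertex graph without $D$-near-twins is reconstructible. The same holds if at most $c_3n/\log\log n$ vertices have a $D$-near-twin.*

For example, every graph with no $K_{2,t}$ subgraph and minimum degree at least $D+t$ is reconstructible. This includes all graphs of girth at least five and minimum degree at least $D+2$.

**Theorem 3.** *Every graph with $n\ge4$ vertices and at least $c_4\,n\log\log n$ edges is edge-reconstructible.*

The first step of our proof also gives the following.

**Theorem 4.** *Let $G$ have $n\ge3$ vertices.*

(a) *If $G$ has maximum degree $\Delta\ge2$ and $\operatorname{loc}(G)\le c_5n/\log\Delta$, then $G$ is reconstructible.*

(b) *If $\operatorname{loc}(G)\le n/(20\log n)$, then $G$ is determined by its $(n-\ell)$-deck for every $\ell\le n/40$.*

A strongly regular graph that is connected and has connected complement has a locating set of size $O(\sqrt n\log n)$ [1]. So (b) applies to all large graphs of this kind. West and Zhu [17] had treated strongly regular graphs for $\ell=2$.

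### Method

Section 2 proves a vertex analogue of the Lovász–Müller inequality. In a counterexample, the subgraph induced by any small locating set has exponentially many more embeddings than the graph has automorphisms. To contradict this, we enlarge a locating set until the subgraph it induces has few automorphisms beyond those of the whole graph.

Section 3 describes the graph by a default adjacency pattern and a sparse graph of deviations. The obstacle to the plan is that this sparse graph may have many small components that look alike but are not isomorphic. Section 4 uses a polynomial method to show that a counterexample has only a limited variety of such components. Section 5 then proves Theorem 1, and Section 6 deduces Theorems 2 and 3. For the general relation between decks and low-degree invariants, see Forman [6] and Grochow and Urisman [7].

### Notation

Let $a_X(u,v)\in\{0,1\}$ indicate adjacency in $X$, with $a_X(u,u)=0$. An *embedding* is an isomorphism onto an induced subgraph, and $\operatorname{emb}(F,X)$ is the number of embeddings of $F$ in $X$. We use **Kelly's lemma** [10]: if $G$ and $H$ have the same order and the same $k$-deck, then $\operatorname{emb}(F,G)=\operatorname{emb}(F,H)$ for every $F$ with at most $k$ vertices.

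## 2. A Lovász–Müller inequality for vertices

Let $I(\Phi,x)=\sum_U x^{|U|}$, where $U$ ranges over the independent sets of a graph $\Phi$.

**Lemma 5.** *If $\Phi$ has $k$ vertices and $\rho\ge1+\sqrt2$, then $|I(\Phi,-1-\rho)|\le\rho^k$.*

*Proof.* We use induction on $k$, the case $k=0$ being trivial. For any vertex $v$,
$$I(\Phi,x)=I(\Phi-v,x)+x\,I(\Phi-N[v],x).$$
Put $x=-1-\rho$. If $v$ is isolated, the right side equals $-\rho\, I(\Phi-v,x)$. Otherwise its absolute value is at most $\rho^{k-1}+(1+\rho)\rho^{k-2}\le\rho^k$. ∎

**Proposition 6.** *Let $G,H$ be non-isomorphic $n$-vertex graphs with the same $(n-\ell)$-deck, where $\ell\ge1$. Let $A$ be locating in $G$, and suppose $r=n-|A|\ge\ell$. Then*
$$\operatorname{emb}(G[A],G)\ \ge\ \tfrac12\,(8/7)^r\,11^{-\ell}\,|\operatorname{Aut}G|.$$
*If $\ell=1$, then*
$$\operatorname{emb}(G[A],G)\ \ge\ 2^{r/2-1}\,|\operatorname{Aut}G|. \tag{1}$$

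*Proof.* Let $\psi$ embed $G[A]$ in $X\in\{G,H\}$. Say that a vertex $v\in V(X)\setminus\psi(A)$ *imitates* $u\in V(G)\setminus A$ if extending $\psi$ by $u\mapsto v$ gives an embedding. Since $A$ is locating, $v$ imitates at most one vertex, which we denote by $\bar v$.

Let $\Phi_\psi$ be the graph on the imitating vertices in which distinct $v,w$ are adjacent if $\bar v=\bar w$ or $a_X(v,w)\ne a_G(\bar v,\bar w)$. It has at most $r$ vertices. Its independent $k$-sets correspond bijectively to pairs consisting of a $k$-set $U\subseteq V(G)\setminus A$ and an extension of $\psi$ to an embedding of $G[A\cup U]$. Hence
$$\sum_{\psi:G[A]\to G}I(\Phi_\psi,x)-\sum_{\psi:G[A]\to H}I(\Phi_\psi,x)
=\sum_{U}x^{|U|}\big(\operatorname{emb}(G[A\cup U],G)-\operatorname{emb}(G[A\cup U],H)\big).$$
By Kelly's lemma, the terms with $|U|\le r-\ell$ vanish, and each sum on the left has $E=\operatorname{emb}(G[A],G)$ terms. The coefficient of $x^r$ is $|\operatorname{Aut}G|$.

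Substitute $x=-1/y$ and multiply by $(-y)^r$. This gives a polynomial $q(y)$ of degree less than $\ell$, with $q(0)=|\operatorname{Aut}G|$. By Lemma 5,
$$|q(y)|\le 2E(1-y)^r\qquad\text{for }0<y\le1-1/\sqrt2 .$$
If $\ell=1$, then $q$ is constant, and taking $y=1-1/\sqrt2$ gives (1).

In general, interpolate $q$ at the points $y_j=(\ell+j)/(8\ell)\in[1/8,1/4]$, for $0\le j<\ell$. The absolute values at $0$ of the Lagrange basis polynomials sum to at most
$$\sum_{j=0}^{\ell-1}\frac{(2\ell)^{\ell-1}}{j!\,(\ell-1-j)!}=\frac{(4\ell)^{\ell-1}}{(\ell-1)!}\le(4e)^\ell\le 11^\ell .$$
Thus $q(0)\le 2E\,(7/8)^r\,11^\ell$. ∎

**Proof of Theorem 4.** Write $k=\operatorname{loc}(G)\ge1$.

(a) Disconnected graphs are reconstructible [10], so assume $G$ is connected. A locating set dominates all but at most one vertex. A dominating set in a connected graph can be made connected by repeatedly adding at most two vertices to merge components. So there is a connected locating set $A$ with $|A|\le3(k+1)\le6k$. Then
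$$\operatorname{emb}(G[A],G)\le n\Delta^{6k}\le n\,2^{6c_5n}.$$
The hypothesis also forces $n\ge1/c_5$. For small $c_5$, this is incompatible with (1).

(b) We may assume $\ell\ge1$, so $n\ge40$. If the claim fails, Proposition 6 and the bound $\operatorname{emb}(G[A],G)\le n^{|A|}$ give
$$0.18\,n\le(n-k)\log(8/7)\le 1+k\log n+\ell\log 11\le1+0.14\,n.$$
This is false for $n\ge40$. ∎

## 3. A sparse description of a counterexample

Throughout Sections 3–5, $G$ and $H$ are non-isomorphic graphs with the same deck, and their order $n$ is sufficiently large. Put
$$s=\lceil\log n\rceil^2,\qquad L=3s,\qquad M=2L^2+1 .$$

For a graph $X$ and a set $S\subseteq V(X)$, partition all of $V(X)$ into *$S$-classes* according to the value of $N(v)\cap S$. Let
$$p_m(X,S)=\sum_{S\text{-classes }C}\min(|C|,m).$$
The *score* of $(X,S)$ is the pair $\big(p_{2L}(X,S)-L|S|,\ p_M(X,S)\big)$.

Choose $(X,S)$ with $X\in\{G,H\}$ and lexicographically maximum score. Interchanging the graphs if necessary, assume $X=G$, and write $V=V(G)$. Comparison with the empty set gives $|S|\le n/L$.

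Call an $S$-class of $G$ a *colour* if it has at least $M$ vertices, and *small* otherwise. For each colour $C$, fix $R_C\subseteq C$ with $|R_C|=M$. Let $W$ be the union of $S$, the small classes, and the sets $R_C$.

A graph $X$ on $V$ is *admissible* if $X[W]=G[W]$ and $X$ is isomorphic to $G$ or $H$. For an admissible $X$, a vertex $y$, and colours $C,C'$, define:

- $d_X(y,C)$ to be the majority value of $a_X(y,\cdot)$ on $R_C$;
- $\delta(C,C')=\delta(C',C)$ to be the majority value of $a_G$ on $R_C\times R_{C'}$.

There are no ties, since $M$ is odd. We omit the subscript $X$ when it is clear. The choice of $S$ and $W$ makes the following lemma hold for all admissible graphs at once.

**Lemma 7.** *Let $X$ be admissible. Say that $u$ has colour $C$, written $\operatorname{col}u=C$, if $u$ lies in the $S$-class of $X$ containing $R_C$.*

(a) *Every vertex outside $W$ has a colour.*

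(b) *For each vertex $y$, at most $L$ coloured vertices $u$ satisfy $a(y,u)\ne d(y,\operatorname{col}u)$. We call them the exceptions of $y$.*

(c) *For each colour $C'$, at most $2L$ coloured vertices $u$ satisfy $d(u,C')\ne\delta(\operatorname{col}u,C')$.*

(d) *For each colour $C$, at most one $x\in S$ satisfies $a(y,x)=d(y,C)$ for all but at most $s$ vertices $y$.*

*Proof.* (a) For $m\le M$,
$$p_m(X,S)\ge p_m(G[W],S)=p_m(G,S).$$
So $(X,S)$ also has maximum score, and $p_M(X,S)=p_M(G[W],S)$. Therefore every vertex outside $W$ lies in a class with at least $M$ members in $W$. Such a class contains some $R_C$.

(b) This is clear for $y\in S$. Otherwise, adding $y$ to $S$ splits the class of colour $C$ into a part of size at least $M/2\ge2L$ and a part of size $b_C$ that is no larger. Splitting a class never decreases $p_{2L}$, so $p_{2L}$ increases by at least $\sum_C\min(b_C,2L)$. Maximality of the score gives $\sum_Cb_C\le L$. Since $M>2L$, the value of $a(y,\cdot)$ on the larger part is $d(y,C)$.

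(c) Fix colours $C,C'$. If $u\in R_C$ and $y\in R_{C'}$ satisfy $d(u,C')\ne d(y,C)$, then one is an exception of the other. There are at most $2LM$ such pairs, so some $u\in R_C$ is in at most $2L$ of them. Thus $d(y,C)$ takes a single value $\varepsilon$ for all but at most $2L$ vertices $y\in R_{C'}$. By (b), $a=\varepsilon$ on at least $(M-2L)(M-L)>M^2/2$ pairs of $R_C\times R_{C'}$. Hence $\varepsilon=\delta(C,C')$.

Now let $u$ be any vertex of colour $C$ with $d(u,C')\ne\delta(C,C')$. For at least $M-3L$ vertices $y\in R_{C'}$ we have
$$a(u,y)=d(u,C')\ne\delta(C,C')=d(y,C),$$
so $u$ is an exception of $y$. Over all colours $C$ together, there are therefore at most $LM/(M-3L)\le2L$ such vertices $u$.

(d) Suppose $x\ne x'$ both have this property. Then $a(\cdot,x)$ and $a(\cdot,x')$ differ on a set of at most $2s$ vertices. The function $a(\cdot,x')$ is constant on each $(S\setminus\{x\})$-class. So whenever $x$ splits such a class, one part lies in that set. Deleting $x$ from $S$ therefore lowers $p_{2L}$ by at most $2s<L$, contradicting maximality of the score. ∎

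Call a vertex $u$ *free* in $X$ if $u\notin W$ and $d(u,C')=\delta(\operatorname{col}u,C')$ for every colour $C'$. Define the *deviation graph* $X^*$ on $V$ as follows. Two non-free vertices are never adjacent. For free $u$ and any $v\ne u$,
$$a_{X^*}(u,v)\equiv a_X(u,v)+d_X(v,\operatorname{col}u)\pmod 2. \tag{2}$$
This is consistent when $v$ is also free, because $\delta$ is symmetric. We record three properties.

**(P1)** Every vertex has at most $L$ free neighbours in $X^*$. This follows from Lemma 7(b).

**(P2)** A free vertex $u$ has at most $3L$ neighbours in $X^*$ outside $W$. Indeed, such a neighbour $v$ is coloured. Either $v$ is an exception of $u$, or
$$d(v,\operatorname{col}u)\ne a(u,v)=\delta(\operatorname{col}v,\operatorname{col}u).$$
Now apply Lemma 7(b) and (c).

**(P3)** The colour of $u$, the values $d(u,\cdot)$, and whether $u$ is free depend only on $X[W\cup\{u\}]$. Adjacency of $u,v$ in $X^*$ depends only on $X[W\cup\{u,v\}]$.

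A *cell* of $X$ is the vertex set of a component of $X^*$ that has at most $s$ vertices, all of them free. The *type* of a set $Q$ of free vertices is the isomorphism class of $X^*[Q]$ as a vertex-coloured graph.

**Lemma 8.** *Let $X,X'$ be admissible, with $X[U]=X'[U]$, and suppose that $V\setminus U$ is a union of cells in each of them. Every colour-preserving isomorphism from $X^*[V\setminus U]$ to $X'^*[V\setminus U]$, extended by the identity on $U$, is an isomorphism from $X$ to $X'$.*

*Proof.* Call the extended map $\sigma$, and note that $W\subseteq U$. We have $d_X(v,C)=d_{X'}(\sigma v,C)$ for all $v$ and $C$. For $v\in U$ this follows from (P3), and for $v\notin U$ it follows from freeness. By (2), $\sigma$ preserves adjacency on all pairs meeting $V\setminus U$. It preserves the remaining pairs by assumption. ∎

## 4. A counterexample has few types of cells

Let $Y$ be a nonempty set of colours. A *$Y$-cell* is a cell whose colours all lie in $Y$. A *$Y$-remnant* is the type of a set $Q\setminus\{w\}$, where $Q$ is a $Y$-cell of $G$, $w\in Q$, and $G^*[Q\setminus\{w\}]$ is nonempty and connected.

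**Proposition 9.** *There are at most $L^{20}|Y|$ distinct $Y$-remnants.*

*Proof.* Suppose there are more, and choose one pair $(Q,w)$ for each. A given type of $Q$ occurs in at most $s$ of these pairs, and $|Q|$ takes at most $s$ values. So we can select pairs $(Q_i,w_i)$, $1\le i\le\tau$, with
$$\tau\ge L^{18}|Y|,$$
such that:

- all $Q_i$ have the same size $h$;
- the types $t_i$ of the $Q_i$ are distinct;
- the types $t_i'$ of the sets $Q_i\setminus\{w_i\}$ are distinct.

These $2\tau$ types are all different. Call them *special*.

Put $T=\{w_1,\dots,w_\tau\}$. Let $\Omega$ be the set of graphs $X$ on $V$ that satisfy $X-T=G-T$ and are isomorphic to $G$ or $H$. As $T\cap W=\emptyset$, all of them are admissible.

A function $f:\Omega\to\mathbb R$ has *degree at most $k$* if it is a linear combination of functions each depending only on $X[(V\setminus T)\cup J]$, for some $J\subseteq T$ with $|J|\le k$. The degree of a product is at most the sum of the degrees.

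**Step 1. No function of degree less than $\tau$ is the indicator of a nonempty set of mutually isomorphic graphs.**

For a graph $X$ on $V$, let $z(X)=\operatorname{emb}(X,G)-\operatorname{emb}(X,H)$. This is positive on copies of $G$, negative on copies of $H$, and zero otherwise.

Let $J\subsetneq T$, and let $F$ be a graph on $(V\setminus T)\cup J$ with $F-J=G-T$. Counting bijections that restrict to embeddings of $F$ gives
$$\sum_{X:\,X[V(F)]=F}z(X)=(\tau-|J|)!\,\big(\operatorname{emb}(F,G)-\operatorname{emb}(F,H)\big)=0,$$
by Kelly's lemma. Thus $\sum_{X\in\Omega}z(X)f(X)=0$ whenever $f$ has degree less than $\tau$. This proves Step 1.

We will obtain a contradiction by constructing such an indicator. Let $\mu_t(X)$ be the number of $Y$-cells of type $t$ in $X$. Let $\mu(X)=(\mu_t(X))_t$, where $t$ ranges over the connected types with at most $s$ vertices and all colours in $Y$.

**Step 2. Each $\mu_t$ has degree at most $2L^2$.**

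For $Q\subseteq V\setminus W$ with $|Q|\le s$, let $e_Q(X)$ indicate that $Q$ consists of free vertices, has type $t$, and has no $X^*$-neighbour in $V\setminus(T\cup Q)$. For $y\in T\setminus Q$, let $g_{Q,y}(X)$ indicate that $y$ has an $X^*$-neighbour in $Q$. Then
$$\mu_t=\sum_Q e_Q\prod_{y\in T\setminus Q}(1-g_{Q,y})
=\sum_Q\ \sum_{J\subseteq T\setminus Q}(-1)^{|J|}\,e_Q\prod_{y\in J}g_{Q,y}.$$
By (P2), every term with $|J|>3Ls$ vanishes on $\Omega$. By (P3), every other term has degree at most $s+3Ls\le2L^2$.

**Step 3. The vector $\mu$ takes at most $\exp(L^3|Y|)$ values on $\Omega$.**

For $X\in\Omega$, let $S_X$ consist of the vertices $x\in S$ that have the property in Lemma 7(d) for some $C\in Y$. Then $|S_X|\le|Y|$.

Let $1\le|Q|\le s$ and $\chi:Q\to Y$. We claim that $Q$ is a cell of $X$ with colouring $\chi$ if and only if the following hold:

1. $Q$ is disjoint from $S_X$ and from every $R_C$ with $C\in Y$.
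2. $a(y,q)=d(y,\chi(q))$ for all $q\in Q$ and $y\notin Q$.
3. The graph on $Q$ joining distinct $q,q'$ when $a(q,q')\ne\delta(\chi(q),\chi(q'))$ is connected.

Necessity follows from (2) and the fact that cells avoid $W$.

Conversely, assume the three conditions. By condition 2, a vertex of $Q\cap S$ would lie in $S_X$, so $Q\cap S=\emptyset$. Condition 2 for $y\in S$ now shows that each $q\in Q$ has colour $\chi(q)$. Together with condition 1, this gives $q\notin W$.

For any colour $C'$, Lemma 7(c) and condition 2 give $a(y,q)=\delta(C',\chi(q))$ for all but at most $2L+s<M/2$ vertices $y\in R_{C'}$. So $q$ is free. By (2), $Q$ is a cell and the graph in condition 3 is $X^*[Q]$. This proves the claim.

The function $\delta$ is fixed, and $d(\cdot,C)$ is defined from $R_C$. Hence $\mu(X)$ is determined by the isomorphism class of the graph $X$ with the marked subsets $S_X$ and $R_C$, $C\in Y$. Since $X$ is isomorphic to $G$ or $H$, the number of such classes is at most
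$$2\,n^{M|Y|}(n+1)^{|Y|}\le\exp(L^3|Y|).$$

**Step 4. Eliminating graphs that differ from $G$ on many special types.**

By (P3), the graph $K=X^*-T$, with its colours and its free vertices, is the same for all $X\in\Omega$. Call a component of $K$ a $Y$-cell of $K$ if it has at most $s$ vertices, all free and with colours in $Y$.

A $Y$-cell of $X$ is *created* if it meets $T$. A $Y$-cell of $K$ is *destroyed* if it has an $X^*$-neighbour in $T$. Apart from these, $X$ and $K$ have the same $Y$-cells. Let the vectors $\alpha(X)$ and $\beta(X)$ count created and destroyed cells by type, and put
$$\nu(X)=\mu(X)-\mu(G)=\big(\alpha(X)-\alpha(G)\big)-\big(\beta(X)-\beta(G)\big). \tag{3}$$
Here $\alpha(G)$ is the indicator vector of $\{t_i\}$, and $\beta(G)$ is that of $\{t_i'\}$. Write $\|\cdot\|$ for the $\ell_1$-norm. We have $\|\alpha(X)\|\le\tau$, and (P1) gives $\|\beta(X)\|\le L\tau$. So $\|\nu(X)\|\le2L\tau$.

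Set $\eta=L^{-5}$ and $b=4L^6$. Call $X$ *far* if $\nu_t(X)\ne0$ for at least $\eta\tau$ special types $t$. Consider the $4\tau b$ functions
$$\nu_t-j\qquad(t\text{ special},\ j\in\mathbb Z,\ 1\le|j|\le b).$$
None vanishes at $G$. At most $2L\tau/b=\eta\tau/2$ coordinates of $\nu(X)$ exceed $b$ in absolute value. So at each far $X$, at least a fraction $\eta/(8b)=1/(32L^{11})$ of these functions vanish.

Multiply together $32L^{14}|Y|+1$ of them, chosen independently and uniformly at random. The product is nonzero at a given far $X$ with probability less than $\exp(-L^3|Y|)$. This event depends only on $\mu(X)$. By Step 3, some such product $f_1$ vanishes at every far $X$.

By Step 2, $f_1$ has degree $O(L^{16}|Y|)=O(\tau/L^2)$. Let $\Omega_1=\{X\in\Omega:f_1(X)\ne0\}$, which contains $G$.

**Step 5. The remaining graphs are close to $G$.**

Let $J(X)$ be the set of vertices of $T$ lying in no $Y$-cell of $X$. We show that
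$$|J(X)|\le\eta\tau\quad\text{and}\quad\|\nu(X)\|\le\eta L^2\tau\qquad\text{for all }X\in\Omega_1. \tag{4}$$

By (3), $\nu_{t_i}(X)=0$ implies $\alpha_{t_i}(X)\ge1$, and $\nu_{t_i'}(X)=0$ implies $\beta_{t_i'}(X)\ge1$. Since $X$ is not far, we can select at least $(1-\eta)\tau$ created cells with distinct types among the $t_i$. Likewise we can select at least $(1-\eta)\tau$ destroyed cells with distinct types among the $t_i'$.

Each created cell meets $T$. Hence $|J(X)|\le\eta\tau$, and at most $\eta\tau$ created cells are unselected. In particular,
$$\|\alpha(X)-\alpha(G)\|\le2\eta\tau.$$

Every destroyed cell is contained in a created cell or has a neighbour in $J(X)$. Each selected created cell has at most $h-1$ vertices outside $T$. Using (P1), the destroyed cells therefore contain at most
$$(h-1)\tau+\eta\tau s+\eta\tau Ls$$
vertices in total. The selected destroyed cells account for at least $(h-1)(1-\eta)\tau$ of these. So at most $\eta\tau(2s+Ls)$ destroyed cells are unselected, and
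$$\|\beta(X)-\beta(G)\|\le\eta\tau(1+2s+Ls).$$
As $s=L/3$, this proves (4).

**Step 6. Isolating one isomorphism class.**

Choose $\nu^0$ of maximum norm among the vectors $\nu(X)$ with $X\in\Omega_1$, and put
$$f_2=\prod_t\ \prod_{\substack{j\in\mathbb Z,\ |j|\le|\nu^0_t|\\ j\ne\nu_t^0}}(\nu_t-j).$$
There are $2\|\nu^0\|$ factors. By Step 2 and (4), $f_2$ has degree at most $4\eta L^4\tau=4\tau/L$.

If $f_2(X)\ne0$, then each $\nu_t(X)$ either equals $\nu_t^0$ or is larger in absolute value. For $X\in\Omega_1$, maximality forces $\nu(X)=\nu^0$. Both $f_1$ and $f_2$ depend only on $\nu$. Hence $f_1f_2$ is a nonzero multiple of the indicator of
$$\Omega_2=\{X\in\Omega:\nu(X)=\nu^0\}\subseteq\Omega_1 .$$

Choose $X_0\in\Omega_2$ for which $J_0=J(X_0)$ is as large as possible. Let $f_3(X)$ indicate that $X$ agrees with $X_0$ on $(V\setminus T)\cup J_0$. By (4), its degree is at most $\eta\tau$.

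Suppose $X\in\Omega_2$ and $f_3(X)=1$. Each component of $X_0^*$ meeting $J_0$ lies within $(V\setminus T)\cup J_0$. It has more than $s$ vertices, a non-free vertex, or a colour outside $Y$. By (P3), the same is true of the component of $X^*$ containing it. Thus $J(X)\supseteq J_0$, and maximality gives $J(X)=J_0$.

The set $U$ of vertices lying in no $Y$-cell of $X$ therefore consists of:

- the vertices of $J_0$;
- the vertices of $K$ lying in no $Y$-cell of $K$;
- the vertices of those $Y$-cells of $K$ that have an $X^*$-neighbour in $J_0$.

This set is the same for $X$ and $X_0$, and $X[U]=X_0[U]$. Since also $\mu(X)=\mu(X_0)$, Lemma 8 gives $X\cong X_0$.

So $f_1f_2f_3$ is a nonzero multiple of the indicator of a nonempty set of copies of $X_0$. Its degree is $O(\tau/L)$, which is less than $\tau$ for large $n$. This contradicts Step 1. ∎

## 5. Proof of Theorem 1

We keep the setting and notation of Section 3.

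**Proposition 10.** *Every locating set $A$ of $G$ is contained in a set $A'$ with $|A'|\le7|A|+21n/L$ and*
$$|\operatorname{Aut}G[A']|\le n^{4n/L}\,L^{47|A'|}\,|\operatorname{Aut}G|.$$

*Proof.* We enlarge $A$ in three stages and then count automorphisms.

**Stage 1: domination.** Form $A_0$ by adding to $A$:

- the set $S$;
- $2L+1$ vertices of each $R_C$;
- every free vertex outside $A$ that has no $G^*$-neighbour in $A$.

By (2), two vertices of the last kind with the same colour would have the same $G$-neighbours in $A$. So there is at most one of each colour. There are at most $n/M$ colours, and hence $|A_0|\le|A|+3n/L$. Every free vertex now lies in $A_0$ or has a $G^*$-neighbour in $A_0$.

**Stage 2: connection.** Start with $B=A_0$. Call a component $P$ of $G^*[B]$ *loose* if all its vertices are free. Suppose a loose $P$ is within $G^*$-distance three of a non-free vertex or of a vertex of $B\setminus P$. Add to $B$ a shortest path from $P$ to that vertex. This adds at most three vertices and reduces the number of loose components. Repeat while possible, and call the result $A_1$. Then $|A_1|\le4|A_0|$.

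Let $P$ be a loose component of $G^*[A_1]$. A vertex at distance exactly two from $P$ would be free and outside $A_1$. It would therefore have a neighbour in $A_0\setminus P$, and the process would not have stopped. So $P$ dominates its component $Q$ of $G^*$. Moreover, all vertices of $Q$ are free, and $Q\cap A_1=P$.

Every cell meets $A_0$. Thus there are at most $|A_0|$ cells, and for each cell $Q$ the set $Q\cap A_1$ is connected and dominating in $G^*[Q]$.

**Stage 3: marking cells.** Call a cell $Q$ *full* if $|Q\setminus A_1|\le2$. Add all vertices of the full cells.

To handle the other cells, start with $Y$ equal to the set of all colours. Each $Y$-remnant uses at most $s$ colours. By Proposition 9, some $C\in Y$ therefore occurs in at most $sL^{20}$ of the $Y$-remnants. Let $\Lambda_C$ be an ordered list of these remnants, and *assign* $C$ to every non-full $Y$-cell in which it occurs. Delete $C$ from $Y$, and repeat until $Y$ is empty. Every non-full cell is assigned exactly one colour.

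For a non-full cell $Q$ with assigned colour $C$, choose a vertex $q\in Q$ of colour $C$ and distinct vertices $w_1,w_2\in Q\setminus(A_1\cup\{q\})$. Both sets $Q\setminus\{w_j\}$ are connected in $G^*$ and contain $q$. So their types belong to $\Lambda_C$. Add $q,w_1,w_2$.

Call the resulting set $A'$. Then $|A'|\le7|A_0|$, as required. For every cell $Q$, the set $Q\cap A'$ is a component of $G^*[A']$.

**Fixing the vertices outside cells.** Let $\Gamma=\operatorname{Aut}G[A']$. Let $Z$ consist of $S$ and one vertex of $A'$ from each component of $G^*$ that has more than $s$ vertices, all free. Then $|Z|\le n/L+n/s=4n/L$.

Let $\Gamma_0\le\Gamma$ be the subgroup fixing $Z$ pointwise and $A'\cap W$ setwise. Then
$$[\Gamma:\Gamma_0]\le n^{4n/L}\,2^{|A'|}.$$
Elements of $\Gamma_0$ preserve $S$-classes. Since $|A'\cap C|>2L$ for each colour $C$, Lemma 7(b) shows that $d(y,C)$ is the majority value of $a(y,\cdot)$ on $A'\cap C$. Thus $\Gamma_0$ preserves each function $d(\cdot,C)$, freeness, and the graph $G^*[A']$.

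Each vertex of $A'\cap W$ has a $\Gamma_0$-orbit of size at most $M$. By Lemma 7(c), each non-free vertex of $A'\setminus W$ has an orbit of size at most $2L$. Pass to the stabilisers of all these vertices, one at a time.

By Stage 2 and the choice of $Z$, the remaining vertices of $A'\setminus Z$ outside cells can be ordered so that each is a free $G^*$-neighbour of a vertex already fixed. By (P1), fixing each of them costs a factor of at most $L$. So the subgroup $\Gamma_1\le\Gamma_0$ fixing all vertices of $A'$ outside cells satisfies
$$[\Gamma_0:\Gamma_1]\le M^{|A'|}.$$

**Labelling the vertices in cells.** For each type in the lists, fix a model of it whose vertex set is an initial segment of the positive integers. For each non-full cell $Q$ and $j\in\{1,2\}$, fix a colour-preserving isomorphism $\pi_{Q,j}$ from $G^*[Q\setminus\{w_j\}]$ to its model. Put $\pi_{Q,j}(w_j)=0$.

Label each $v\in Q\cap A'$ with:

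- whether $v=q$;
- the positions in $\Lambda_C$ of the types of $Q\setminus\{w_1\}$ and $Q\setminus\{w_2\}$, where $C$ is the colour assigned to $Q$;
- the numbers $\pi_{Q,1}(v)$ and $\pi_{Q,2}(v)$.

Give all vertices of full cells one further label. The number of possible labels is at most $2(sL^{20})^2(s+1)^2+1\le L^{44}$. So the label-preserving subgroup $\Gamma_2\le\Gamma_1$ satisfies
$$[\Gamma_1:\Gamma_2]\le L^{44|A'|}.$$

**Every $\sigma\in\Gamma_2$ extends to an automorphism of $G$.** The map $\sigma$ induces a permutation $Q\mapsto Q'$ of the cells, with $\sigma(Q\cap A')=Q'\cap A'$. By Lemma 8, it suffices to extend $\sigma$ on each cell to a colour-preserving isomorphism $G^*[Q]\to G^*[Q']$. If $Q$ is full, then so is $Q'$, and there is nothing to do.

Otherwise, the labels show that $\sigma$ maps $q,w_1,w_2$ to the corresponding vertices $q',w_1',w_2'$ of $Q'$. In particular, $Q$ and $Q'$ have the same assigned colour, so their list positions refer to the same types. For $j=1,2$, the map
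$$\varphi_j=\pi_{Q',j}^{-1}\circ\pi_{Q,j}:\ Q\setminus\{w_j\}\to Q'\setminus\{w_j'\}$$
is therefore a colour-preserving isomorphism. It agrees with $\sigma$ wherever both are defined.

Let $u\in Q\setminus A'$. Then $\varphi_1(u)$ and $\varphi_2(u)$ lie in $Q'\setminus A'$ and have the same colour. They have the same $G^*$-neighbours in $(Q'\cap A')\setminus\{w_1',w_2'\}$, a set which contains $Q'\cap A$. They have no $G^*$-neighbours outside $Q'$. By (2), they have the same $G$-neighbours in $A$. Since $A$ is locating, $\varphi_1(u)=\varphi_2(u)$.

Thus $\varphi_1$ and $\varphi_2$ combine into a bijection $Q\to Q'$ extending $\sigma$ on $Q\cap A'$. The pair $\{w_1,w_2\}$ is preserved by $\sigma$, and every other pair is preserved by $\varphi_1$ or $\varphi_2$. This is the required isomorphism.

It follows that $|\Gamma_2|\le|\operatorname{Aut}G|$. Multiplying the three indices and using $2ML^{44}\le L^{47}$ completes the proof. ∎

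**Proof of Theorem 1.** First note that two graphs with the same deck have locating numbers differing by at most one. Indeed, a minimum locating set of one graph omits some vertex $w$. Transfer the set to the other graph along an isomorphism between the card of $w$ and the card of some vertex $w'$, and add $w'$. The result is locating.

Now let $n$ be large. Suppose that $G,H$ are non-isomorphic with the same deck, and that one of them has locating number at most $n/(1500\log\log n)$. After the possible interchange in Section 3, $G$ has a locating set $A$ of size at most $n/(1500\log\log n)+1$.

Take $A'$ from Proposition 10. It is locating, and
$$|A'|\le\Big(\frac7{1500}+o(1)\Big)\frac n{\log\log n}=o(n).$$
We have $\log L=(2+o(1))\log\log n$ and $n^{4n/L}=2^{o(n)}$. Therefore
$$\operatorname{emb}(G[A'],G)\le\binom n{|A'|}\,|\operatorname{Aut}G[A']|\le 2^{(658/1500+o(1))n}\,|\operatorname{Aut}G|.$$
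On the other hand, (1) gives
$$\operatorname{emb}(G[A'],G)\ge2^{(1/2-o(1))n}\,|\operatorname{Aut}G|.$$
This is a contradiction.

The theorem thus holds with constant $1/1500$ for all large $n$. Since $\operatorname{loc}(G)\ge1$, decreasing $c_1$ makes the statement vacuous for the remaining values of $n$. ∎

## 6. Near-twins and edge reconstruction

**Lemma 11.** *Let $D\ge2$ be an integer, and let $B$ be the set of vertices of an $n$-vertex graph $G$ that have a $D$-near-twin. Then*
$$\operatorname{loc}(G)\le|B|+O\Big(\frac{n\log D}{D}\Big).$$

*Proof.* Choose $S$ maximising $p_{2D}(G,S)-D|S|$, so that $|S|\le n/D$. Call an $S$-class *large* if it has at least $4D$ vertices. Exactly as in Lemma 7(b), each vertex $y$ has constant adjacency to each large class, apart from at most $D$ exceptions in total.

If $y$ distinguishes two vertices of a large class, then one of them is an exception of $y$. So in each large class, all but at most one of the vertices outside $B$ are exceptions of at least $D/2$ vertices. Let $B'$ be the set of leftover vertices. Then $|B'|\le n/(4D)$.

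Choose independent random sets $S_1,S_2$, each containing every vertex independently with probability $\min(1,4\ln D/D)$. Fix $u\notin B\cup B'$.

With probability at least $1-D^{-2}$, the $(S\cup S_1)$-class of $u$ has fewer than $4D$ vertices. This is automatic if its $S$-class is not large. Otherwise it holds whenever $S_1$ contains a vertex of which $u$ is an exception.

Given this event, $S_2$ fails to distinguish $u$ from some other member of that class with probability at most $4D\cdot D^{-4}$.

Take $S\cup S_1\cup S_2$ together with all vertices that are not alone in their $(S\cup S_1\cup S_2)$-class. This set is locating, and its expected size is at most $|B|+O(n\log D/D)$. ∎

**Proof of Theorem 2.** Take $c_3=c_1/2$. For sufficiently large $c_2$, the error term in Lemma 11 is at most $c_1n/(2\log\log n)$. Theorem 1 then applies. ∎

**Proof of Theorem 3.** Let $G$ have $m\ge c_4n\log\log n$ edges, and let $\mathcal L(G)$ be its line graph. Let $A\subseteq E(G)$ consist of a spanning tree of each component with at least five vertices, and all edges of the smaller components. Then $|A|\le2n$.

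We claim that $A$ is locating in $\mathcal L(G)$. Suppose $e,f\in E(G)\setminus A$ meet the same edges of $A$. Then they lie in the same component, which has at least five vertices. Regard edges as two-element sets. Each edge of the spanning tree meets both $e$ and $f$ in one vertex, or meets neither. It therefore meets $e\triangle f$ in an even number of vertices. Since the tree is connected, $e\triangle f$ is empty or is the whole component. As $|e\triangle f|\le4$, we get $e=f$.

Since $m\le n^2$, we have $\log\log m\le2\log\log n$. For large $c_4$ it follows that $m\ge4$ and
$$\operatorname{loc}(\mathcal L(G))\le2n\le \frac{c_1m}{\log\log m}.$$
By Theorem 1, $\mathcal L(G)$ is reconstructible.

Let $H$ have the same edge-deleted subgraphs as $G$. Since $\mathcal L(G-e)=\mathcal L(G)-e$, the two line graphs have the same deck, so they are isomorphic. By Whitney's theorem [18], connected graphs with at least one edge and isomorphic line graphs are isomorphic, except for the pair $K_3$ and $K_{1,3}$. So $G$ and $H$ have the same components, except possibly for the numbers of copies of $K_3$, $K_{1,3}$ and $K_1$. The total number of $K_3$ and $K_{1,3}$ components is the same in both.

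Each triangle survives in exactly $m-3$ edge-deleted subgraphs, so $G$ and $H$ have equally many triangles. Hence they have equally many $K_3$ components, and equally many $K_{1,3}$ components. They have the same order, so they also have equally many isolated vertices. Thus $G\cong H$. ∎

## 7. What remains

We have not settled either conjecture in full. The methods here say nothing about graphs whose locating number is a constant fraction of $n$, which include all graphs of fixed maximum degree except as covered by Theorem 4(a). They therefore complement structural results such as [9] and do not contain them. It is natural to ask whether the factor $\log\log n$ can be removed from Theorem 1. By the proof of Theorem 3, this would establish the edge reconstruction conjecture for all graphs whose average degree exceeds an absolute constant.
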